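\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.9cm]{geometry}

\title[Area preserving actions of mapping class groups]
{Area preserving actions of braid groups and mapping class groups on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\newcommand\HH{\mathbb{H}}
\newcommand\DM{\mathcal{D}(M,\omega)}
\newcommand\Hd{\mathcal{H}}
\newcommand\id{\mathrm{id}}
\newcommand\wrm[1]{\mathop{\wr}\limits_{\ZZ_{#1}}}
\DeclareMathOperator{\Mod}{Mod}
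\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Flux}{Flux}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\begin{abstract}
Let $\Mod(\Sigma_g)$ be the mapping class group of a closed orientable surface of genus $g$.
J.~Franks and M.~Handel asked whether a finite index subgroup of $\Mod(\Sigma_g)$ can act faithfully on a closed surface by area preserving $C^\infty$ diffeomorphisms.
We prove that this happens if and only if $g\leq 2$.

The actions are built from iterated wreath products with $\ZZ$ over finite cyclic groups.
The same construction embeds every finitely generated RFRS group, and so every pure braid group, into the group of compactly supported area preserving $C^\infty$ diffeomorphisms of the $2$-disk.
The obstruction for $g\geq3$ comes from a theorem on central elements in groups of area preserving diffeomorphisms of surfaces of arbitrary genus.
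\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a closed connected oriented surface with a smooth area form $\omega$, and let $\DM$ be the group of $C^\infty$ diffeomorphisms of $M$ preserving $\omega$.
Write $\Hd$ for the group of area preserving $C^\infty$ diffeomorphisms of the unit disk $D^2\subset\CC$ that are fixed near $\partial D^2$.
A small Darboux disk in $M$ yields an embedding $\Hd\subset\DM$.
Let also $\Sigma_g$ be the closed orientable surface of genus $g$, $\Mod(\Sigma_g)$ its mapping class group, and $P_n$ the pure braid group on $n$ strands.

J.~Franks and M.~Handel asked whether some finite index subgroup of $\Mod(\Sigma_g)$ embeds into $\DM$ for some $M$, see \cite[Question~1.9]{FH12} and \cite[\S1]{FH13}.
No relation between $M$ and $\Sigma_g$ is assumed here, and the isotopy classes of the acting diffeomorphisms are not prescribed.

Theorem~\ref{th:main} below answers this question for every $g$.
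Its affirmative part rests on the wreath products which S.~Maksymenko \cite{Ma} found in the stabilizers of smooth functions on surfaces.

\subsection{Preliminaries}
The closest earlier results are collected in the next statement.

\begin{theorem}\label{th:known}
{\rm 1)} {\rm\cite{Kap,KK}.} Every right-angled Artin group embeds into $\Hd$, and so into each $\DM$.

{\rm 2)} {\rm\cite{FH13}.} For $g\geq2$ no finite index subgroup of $\Mod(\Sigma_g)$ acts faithfully on $S^2$ by {\bfseries real analytic} area preserving diffeomorphisms.

{\rm 3)} {\rm\cite{FH12}.} Suppose a finite index subgroup of $\Mod(\Sigma_g)$ embeds into $\mathcal{D}(S^2,\omega)$.
Then for $1\leq k\leq g-1$ the mapping class group of the genus $k$ surface with one boundary component has a finite index subgroup which maps onto $\ZZ$.

{\rm 4)} {\rm\cite{BKK}.} A finite index subgroup of $\Mod(\Sigma_g)$ can act faithfully on the circle by $C^2$ diffeomorphisms only if $g\leq1$.
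\end{theorem}

Statement 3) concerns only $M=S^2$, and it gives an obstruction only conditionally on the vanishing of virtual first Betti numbers.

\subsection{Wreath products $A\wrm{m}\ZZ$}
For a group $A$ and $m\geq1$, the group $A\wrm{m}\ZZ$ consists of pairs $(\alpha,a)$, where $\alpha:\ZZ_m\to A$ is a map and $a\in\ZZ$, with the product
\begin{equation}\label{eq:wreath}
(\alpha,a)(\beta,b)=(\gamma,a+b),\qquad \gamma(j)=\alpha(j+b)\,\beta(j).
\end{equation}
It is shown in \cite{Ma} that this operation and direct products generate exactly the fundamental groups of orbits of Morse functions on compact orientable surfaces other than $S^2$ and $T^2$.
The geometric reason is that a symmetry of a function on $D^2$ turns a ring of $m$ subdisks, and since the boundary is fixed, the amount of turning is an integer rather than a residue modulo $m$.

We use this mechanism in the opposite direction, in order to build actions of a given group.
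An epimorphism $G\to\ZZ$ embeds $G$ into a product $H\wrm{m}\ZZ$ for \emph{every} $m$, and for large $m$ the corresponding turns are $C^\infty$ small.
This step can be iterated for the following class of groups.

\begin{definition}\label{def:rfrs}\cite{Ag}.
A group $G$ is \emph{RFRS} (residually finite rationally solvable) if it has finite index normal subgroups $G=G_0\supset G_1\supset\cdots$ with trivial intersection such that $G_{i+1}$ contains the kernel of $G_i\to H_1(G_i;\QQ)$ for all $i$.
\end{definition}

\begin{theorem}\label{th:rfrs}
Every finitely generated RFRS group embeds into $\Hd$.
Every pure braid group $P_n$ embeds into $\Hd$.
\end{theorem}

X.~Wu and S.~Ye \cite{WY} recently proved that pure braid groups are RFRS but in general not virtually special.
So the known route through right-angled Artin groups is not available for them.

\subsection{Central elements}
The obstruction to an action is formulated in the following terms.

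\begin{definition}
A central element $f$ of a group $G$ is \emph{virtually null} if, for each finite index subgroup $G_0\subset G$, every power of $f$ lying in $G_0$ has finite order in the abelianization of $G_0$.
\end{definition}

\begin{theorem}\label{th:central}
Let $G\subset\DM$ be a finitely generated group having a virtually null central element of infinite order.
Then $M$ is a torus, and the identity is the only Hamiltonian diffeomorphism commuting with all elements of $G$.
\end{theorem}

Our main result combines these two theorems.

\begin{theorem}\label{th:main}
For $g\geq0$ the following conditions are equivalent:
\begin{enumerate}
\item $g\leq2$;
\item a finite index subgroup of $\Mod(\Sigma_g)$ embeds into $\Hd$, and so into $\DM$ for every $(M,\omega)$;
\item $\Mod(\Sigma_g)$ itself embeds into $\DM$ for some $(M,\omega)$;
\item a finite index subgroup of $\Mod(\Sigma_g)$ embeds into $\DM$ for some $(M,\omega)$.
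\end{enumerate}
\end{theorem}

Theorems~\ref{th:rfrs}, \ref{th:central} and~\ref{th:main} are established in \S\ref{sect:disk}, \S\ref{sect:central} and \S\ref{sect:main} respectively.

\begin{remark}
The case $g=2$ shows that statement 2) of Theorem~\ref{th:known} fails for $C^\infty$ diffeomorphisms.
For $g\geq3$ the proof uses both $C^\infty$ smoothness and the invariance of area, and we make no claim about actions lacking one of these properties.
\end{remark}

\begin{remark}
Orientability is not essential in condition (4).
Area preserving diffeomorphisms of a non-orientable surface have unique orientation preserving lifts to the orientation cover, and on an orientable surface one can pass to a subgroup of index at most $2$.
\end{remark}

\begin{remark}
The torus does occur in Theorem~\ref{th:central}.
For irrational $\alpha$ the maps $(x,y)\mapsto(x+y,y)$ and $(x,y)\mapsto(x,y+\alpha)$ generate a Heisenberg group, whose center is virtually null.
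\end{remark}

\section{Actions on the $2$-disk}\label{sect:disk}

\begin{definition}
An element $g$ of a group $G$ is \emph{visible at depth $d$} if there are subgroups $G=G_0\supset\cdots\supset G_d\ni g$, homomorphisms $\phi_i:G_i\to\ZZ$ and integers $m_i\geq1$ such that
\[
G_{i+1}=\phi_i^{-1}(m_i\ZZ)\quad (0\leq i<d),\qquad \phi_d(g)\neq0.
\]
It is \emph{visible} if this holds for some $d$.
\end{definition}

Two properties follow directly from the definition.
\begin{itemize}
\item[(V1)] If $\psi:G'\to G$ is a homomorphism and $\psi(g)$ is visible at depth $d$, then so is $g$. Indeed, one can pull the chain back.
\item[(V2)] If $H$ is the kernel of a composition $G\to\ZZ^r\to\ZZ_m^r$, where the second map is reduction modulo $m$, then every element visible in $H$ is visible in $G$. Indeed, $H$ is reached from $G$ in $r$ steps.
\end{itemize}

Fix a $C^\infty$ function $\chi:[0,1]\to[0,1]$ equal to $1$ on $[0,3/4]$ and to $0$ near $1$, and put
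\[
R_t(z)=e^{2\pi i t\chi(|z|)}z .
\]
This is a flow in $\Hd$, and $R_t\neq\id$ for $t\neq0$.

For each $m\geq1$ choose a round disk $D_0\subset\{|z|<3/4\}$ whose images $D_j=R_{j/m}(D_0)$, $j\in\ZZ_m$, are pairwise disjoint.
Given $a\in\Hd$, let $a^{(0)}$ be its conjugate by a fixed similarity $D^2\to D_0$, extended by the identity, and let $a^{(j)}=R_{j/m}\,a^{(0)}R_{-j/m}$.
As $R_1$ is fixed on $\{|z|\leq3/4\}$, the map $a^{(j)}\in\Hd$ depends only on $j$ modulo $m$.
Comparing with Eq.~\eqref{eq:wreath} we see that
\[
\Theta_m:\Hd\wrm{m}\ZZ\longrightarrow\Hd,\qquad
\Theta_m(\alpha,k)=R_{k/m}\prod_{j\in\ZZ_m}\alpha(j)^{(j)},
\]
is a homomorphism.
For fixed $m$ and $k$ it is continuous in $\alpha$ for the $C^\infty$ topology.

\begin{lemma}\label{lm:small}
Let $g$ be a visible element of a group $G$, let $S\subset G$ be finite, and let $\mathcal{U}$ be an open $C^\infty$ neighbourhood of $\id$ in $\Hd$.
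Then there is a homomorphism $\rho:G\to\Hd$ with $\rho(S)\subset\mathcal{U}$ and $\rho(g)\neq\id$.
\end{lemma}
\begin{proof}
We argue by induction on the depth $d$, for all $G$, $S$ and $\mathcal{U}$ at once.
If $\phi_0(g)\neq0$, which is the case for $d=0$, take $\rho(x)=R_{t\phi_0(x)}$ with small $t>0$.
If $\phi_0$ is the zero homomorphism, then $G_1=G$ and the depth can be decreased.

Otherwise $\phi_0$ is a multiple of an epimorphism $\phi:G\to\ZZ$ with $\phi(g)=0$.
Choose a multiple $m$ of $m_0$ so large that $R_{\phi(s)/m}\in\mathcal{U}$ for all $s\in S$, and put $H=\phi^{-1}(m\ZZ)$.
Then $g\in H\subset G_1$, so by (V1) $g$ is visible in $H$ at depth $d-1$.

Take $u\in G$ with $\phi(u)=1$, let $[j]\in\{0,\dots,m-1\}$ be the residue of $j$, and define
\[
\sigma_x:\ZZ_m\to H,\qquad \sigma_x(j)=u^{-[j+\phi(x)]}\,x\,u^{[j]},\qquad x\in G.
\]
Then $\sigma_{xy}(j)=\sigma_x(j+\phi(y))\,\sigma_y(j)$.
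Hence $x\mapsto(\sigma_x,\phi(x))$ is a homomorphism $G\to H\wrm{m}\ZZ$.
It is a form of the Krasner--Kaloujnine embedding \cite{KrK}, and an algebraic counterpart of the isomorphism in \cite[\S3]{Ma}.

Now that $m$ is fixed, there is an open neighbourhood $\mathcal{U}'$ of $\id$ such that $\Theta_m(\alpha,\phi(s))\in\mathcal{U}$ whenever $s\in S$ and all values of $\alpha$ lie in $\mathcal{U}'$.
By induction there is $\rho':H\to\Hd$ with $\rho'(g)\neq\id$ which sends the finite set $\{\sigma_s(j)\mid s\in S,\ j\in\ZZ_m\}$ into $\mathcal{U}'$.
Put
\[
\rho(x)=\Theta_m(\rho'\circ\sigma_x,\ \phi(x)).
\]
Then $\rho(S)\subset\mathcal{U}$.
Since $\phi(g)=0$ and $\sigma_g(0)=g$, the map $\rho(g)$ agrees on $D_0$ with $\rho'(g)^{(0)}$, so it is non-trivial.
\end{proof}

Gaining smallness from rotations of very high order is familiar from \cite{AK,CH}.
The next step is the standard way of assembling small actions, cf.~\cite{FF}.

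\begin{proposition}\label{pr:embed}
If all non-trivial elements of a countable group $G$ are visible, then $G$ embeds into $\Hd$.
\end{proposition}
\begin{proof}
Enumerate $G\setminus\{1\}=\{g_1,g_2,\dots\}$ and choose pairwise disjoint round disks $B_1,B_2,\dots$ in $\{|z|<1/2\}$.
By Lemma~\ref{lm:small} and rescaling there are homomorphisms $\rho_n:G\to\Hd$ supported in $B_n$ such that
\[
\rho_n(g_n)\neq\id,\qquad \|\rho_n(g_i)-\id\|_{C^n}\leq2^{-n}\quad(i\leq n).
\]
For each $g\in G$ the series $\rho(g)=\id+\sum_n(\rho_n(g)-\id)$ converges in every $C^r$ norm.
Its sum equals $\rho_n(g)$ on $B_n$ and is fixed outside these disks.
Therefore $\rho(gh)=\rho(g)\rho(h)$, each $\rho(g)$ belongs to $\Hd$, and $\rho$ is injective.
\end{proof}

The following lemma is a reformulation of the theorem of Wu and Ye \cite{WY}.
For completeness we include a proof.
Like theirs, it uses the Fadell--Neuwirth sequence and coverings of planar surfaces.

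\begin{lemma}\label{lm:braids}
Every non-trivial $b\in P_n$ is visible.
\end{lemma}
\begin{proof}
Regard $P_n$ as the fundamental group of the space $C_n$ of $n$-tuples $(z_1,\dots,z_n)$ of distinct points of $\CC$.
Let $\lk_{ij}:P_n\to\ZZ$ be the winding number of $z_j-z_i$.
Forget the last strand repeatedly, as long as the image of $b$ remains non-trivial.
By (V1) we may then assume that $b$ lies in the kernel of $P_n\to P_{n-1}$, which is the free group $F=\pi_1(\CC\setminus\{z_1,\dots,z_{n-1}\},z_n)$.

Call a free basis $x_1,\dots,x_{n-1}$ of $F$ \emph{peripheral} if each $x_j$ is freely homotopic to a small positive circle around $z_j$.
Let $l$ be the least length of $b$ with respect to such a basis.
We use induction on $l$, for all $n$ at once.

The exponent sum of $x_j$ in $b$ equals $\lk_{jn}(b)$.
If one of these sums is non-zero, as happens for $l=1$, then $b$ is visible.
So assume that they all vanish.
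Choose a letter $x_i$ occurring in $b$ and put $m=2l+1$.

Consider the covering of $C_n$ formed by the tuples $z$ together with roots $w_j$ of the equations $w_j^m=z_j-z_i$, $j\neq i$.
Its fundamental group $H\subset P_n$ is the common kernel of the $\lk_{ij}$ modulo $m$, and $b\in H$.
The points
\[
0,\qquad \zeta w_j\quad(\zeta^m=1,\ j\neq i,n),\qquad w_n
\]
are pairwise distinct, so they define a homomorphism $\Psi:H\to P_{m(n-2)+2}$.
In the braid $\Psi(b)$ only the last point $w_n$ moves, and it follows the lift of the loop $b$ under $w\mapsto z_i+w^m$.

The latter covering corresponds to the subgroup of $F$ with the Schreier basis
\[
x_i^m,\qquad x_i^kx_jx_i^{-k}\quad(j\neq i,\ |k|\leq l).
\]
This basis is peripheral: $x_i^m$ surrounds $0$, and for fixed $j$ the other elements surround the $m$ preimages of $z_j$.
As the exponent sum of $x_i$ in $b$ is zero, $b$ is a product of elements $x_i^kx_j^{\pm1}x_i^{-k}$ with $|k|\leq l$, one for each letter of $b$ different from $x_i^{\pm1}$.
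Thus $\Psi(b)$ has length less than $l$ and is visible by induction.
By (V1) and (V2), $b$ is visible in $P_n$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:rfrs}}
For $P_n$ apply Lemma~\ref{lm:braids} and Proposition~\ref{pr:embed}.

Let $G$ be a finitely generated group with a chain $\{G_i\}$ as in Definition~\ref{def:rfrs}, and let $g\neq1$.
Take the largest $i$ with $g\in G_i$.
Then $g$ is non-zero in $H_1(G_i;\QQ)$, so it is visible in $G_i$.

Suppose $g$ is visible in $G_{j+1}$, and let $G_j\to\ZZ^r$ be the maximal free abelian quotient.
If $g$ has non-zero image in $\ZZ^r$, it is visible in $G_j$.
Otherwise choose $m$ such that the kernel of $G_j\to\ZZ_m^r$ lies in $G_{j+1}$.
This kernel contains $g$, so $g$ is visible in $G_j$ by (V1) and (V2).
Hence $g$ is visible in $G$, and Proposition~\ref{pr:embed} applies. \qed

\section{Invariant measures on fixed point sets}\label{sect:measures}

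Rotation numbers give homomorphisms only when they are averaged over measures invariant under the whole group.
The next proposition supplies such measures without any amenability assumption.

\begin{proposition}\label{pr:measure}
Let $N$ be a surface without boundary, not necessarily compact, with an area form $\omega$.
Let $F$ be a $C^\infty$ diffeomorphism of $N$ preserving $\omega$, and let $G$ be a finitely generated group of such diffeomorphisms commuting with $F$.
Suppose $P\subset\Fix F$ is non-empty, compact, $G$-invariant and open in $\Fix F$.
Then $P$ carries a $G$-invariant Borel probability measure.
\end{proposition}
\begin{proof}
Let $S$ be a finite symmetric generating set of $G$, and denote area by $|\cdot|$.

{\bf Step 1.}
{\em It suffices to find, for each $\eta>0$, constants $C>1$ and $s,c>0$ with $C^s<1+\eta$, and Borel sets $A_\varepsilon$ increasing with $\varepsilon$, such that for small $\varepsilon>0$
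\begin{equation}\label{eq:folner}
g(A_\varepsilon)\subset A_{C\varepsilon}\quad(g\in S),\qquad |A_\varepsilon|\geq c\,\varepsilon^s,
\end{equation}
and every neighbourhood of $P$ contains some $A_\varepsilon$.}

Indeed, suppose $|A_{C\varepsilon}|\geq(1+\eta)|A_\varepsilon|$ for all small $\varepsilon$.
Then $|A_{C^{-n}\varepsilon}|\leq(1+\eta)^{-n}|A_\varepsilon|$, which contradicts Eq.~\eqref{eq:folner} for large $n$.
Hence there are arbitrarily small $\varepsilon$ such that
\[
|g(A_\varepsilon)\,\triangle\,A_\varepsilon|\leq2\,|A_{C\varepsilon}\setminus A_\varepsilon|\leq2\eta\,|A_\varepsilon|,\qquad g\in S.
\]
Let $\eta\to0$ and choose these sets in smaller and smaller neighbourhoods of $P$.
Any weak limit of the normalized areas on them is a $G$-invariant probability measure on $P$.

\smallskip
{\bf Step 2.}
{\em Suppose $F$ is tangent to the identity to infinite order at some $p\in P$.}
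Fix a Riemannian distance $d$ and a compact neighbourhood $V$ of $P$ with $V\cap\Fix F=P$, and put
\[
A_\varepsilon=\{x\in V\mid d(x,Fx)<\varepsilon\}.
\]
These sets shrink to $P$.
Since $d(gx,Fgx)=d(gx,gFx)$, the inclusion in Eq.~\eqref{eq:folner} holds with a Lipschitz constant $C>1$ of the generators near $P$.
For every $k$ the set $A_\varepsilon$ contains a ball about $p$ of radius $c_k\varepsilon^{1/k}$.
So we can take $s=2/k$ with $k$ as large as we wish.

\smallskip
{\bf Step 3.}
{\em Suppose $F-\id$ vanishes to finite order at every point of $P$.}
This order is upper semicontinuous, so it attains its maximum $k\geq1$ on a compact $G$-invariant set $Q\subset P$.
If $Q$ is finite, we are done.
Otherwise the set $Q'$ of its accumulation points is non-empty, compact and $G$-invariant.

For $x\in Q$ write in a Darboux chart
\[
F(x+w)=x+w+J_x(w)+O(|w|^{k+1}),
\]
where $J_x\neq0$ is a homogeneous polynomial map of degree $k$.
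As a self-map of $T_xN$ it does not depend on the chart, it is continuous in $x$, and $J_{gx}\circ D_xg=D_xg\circ J_x$ for $g\in G$.

Let $x\in Q'$, and let $e\neq0$ be a limit direction of a sequence of points of $Q$ tending to $x$.
All derivatives of $F-\id$ of order $k-1$ vanish on $Q$, whence the derivative of $J_x$ along $e$ is zero.
Thus $J_x(w)=\omega(e,w)^k\,u$ for some vector $u\neq0$.
The terms of degree $k-1$ in the identity $\det DF=1$ give $\operatorname{div}J_x=0$.
(For $k=1$ we use here that $J_x$ has rank one.)
This means that $\omega(e,u)=0$.
After rescaling $e$ we obtain
\[
J_x(w)=\pm\,\omega(e_x,w)^k\,e_x
\]
for a vector $e_x\neq0$ which is unique up to sign.
Consequently $\pm e_x$ is continuous on $Q'$, and $D_xg(e_x)=\pm e_{gx}$.

Let $e'_x$ be the vector orthogonal to $e_x$ in some fixed metric and satisfying $\omega(e_x,e'_x)=1$.
In the frames $(e_x,te'_x)$, $t>0$, the map $D_xg$ has the matrix
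\[
\pm\begin{pmatrix}1&t\,a(g,x)\\0&1\end{pmatrix},
\]
where $a$ is bounded on $S\times Q'$ and does not depend on $t$.
Given $C>1$, declare these frames orthonormal for a small $t$.
Extend the resulting continuous metric from $Q'$ to $N$ and approximate it by a smooth one.
In the new metric $\|Dg\|<C$ near $Q'$ for all $g\in S$.
Then the $\varepsilon$-neighbourhoods $A_\varepsilon$ of $Q'$ satisfy Eq.~\eqref{eq:folner} with $s=2$, and $C$ can be taken arbitrarily close to $1$.
\end{proof}

\section{Annular coverings}\label{sect:annuli}

Annular coverings and their flux were applied to periodic points in \cite{FH03}.
Here we make that method equivariant.
We will use the following known results.

\begin{theorem}\label{th:tools}
{\rm 1)} {\rm(Bonatti--Guillou, \cite{Gu}, see also \cite[\S6]{BCLP}).}
Let $F$ be a fixed point free homeomorphism of a closed annulus isotopic to the identity.
Then some essential simple closed curve, or some simple arc joining the two boundary circles, is disjoint from its image under $F$.

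{\rm 2)} {\rm\cite{Kat}.}
A $C^\infty$ diffeomorphism of $M$ with positive topological entropy has a hyperbolic periodic point of saddle type.

{\rm 3)} {\rm\cite[Theorem~1.2]{FH03}.}
Let $h\in\DM$ have zero entropy.
Then some power of $h$ is isotopic relative to $\Fix h$ to a product of powers of Dehn twists about finitely many disjoint curves in $M\setminus\Fix h$.
\end{theorem}

Statement 3) is the zero entropy case of the Franks--Handel normal form.
Pseudo-Anosov pieces are absent, and the periodic pieces become trivial after taking a power.

Fix a conformal structure on $M$.
Let $\HH$ be the Poincar\'e disk and $\overline{\HH}$ its closure.
A \emph{marked domain} is a pair $(W,c)$, where $W\subset M$ is a connected open set with conformal universal covering $\pi:\HH\to W$, and $c\subset W$ is an oriented simple closed curve represented by a hyperbolic deck transformation $T$.
Then
\[
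A=\tilde A/\langle T\rangle,\qquad\text{where }\tilde A=\overline{\HH}\setminus\Fix T,
\]
is a closed annulus, and $\Int A$ covers $W$.
We identify $\tilde A$ with $\RR\times[0,1]$ so that $T(x,y)=(x+1,y)$.

Say that $g\in\DM$ \emph{preserves} $(W,c)$ if it leaves invariant $W$ and the free homotopy class of $c$ in $W$.
Then $g|_W$ has a lift $\tilde g$ commuting with $T$, unique up to powers of $T$.
This lift is quasiconformal, so it extends to a homeomorphism of $\overline{\HH}$.
Thus a group preserving $(W,c)$ acts on $A$ by homeomorphisms $\hat g$ isotopic to the identity.
On $\Int A$ they are smooth and preserve the lift of $\omega$, which we write as $d\theta$.
The form $\hat g^*\theta-\theta$ is closed, and its integral $\Flux(g)$ over the core of $A$ defines a homomorphism of that group to $\RR$.

The increment of the coordinate $x$ under $\tilde g$ is a continuous function $\delta_{\tilde g}$ on $A$.
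For a $\hat g$-invariant probability measure $\mu$ on $A$ put
\[
\tau_\mu(\tilde g)=\int_A\delta_{\tilde g}\,d\mu .
\]
For fixed $\mu$ this number is additive in $\tilde g$, and $\tau_\mu(T)=1$.
For fixed $\tilde g$ its values form an interval $I(\tilde g)$, which contains the translation numbers of $\tilde g$ on both boundary lines.
We say that $g$ \emph{twists} $(W,c)$ if $I(\tilde g)$ is not a point.

\begin{lemma}\label{lm:two_measures}
Let $G\subset\DM$ be a finitely generated group preserving $(W,c)$.
Suppose a central element $h\in G$ twists $(W,c)$ and $\Flux(h)=0$.
Then there are $G$-invariant probability measures $\mu_1,\mu_2$ with compact supports in $\Int A$ such that $\tau_{\mu_1}(\tilde h)\neq\tau_{\mu_2}(\tilde h)$.
\end{lemma}
\begin{proof}
Let $p/q$, $q>0$, be a rational number in the interior of $I(\tilde h)$ which differs from the two boundary translation numbers.
Put $\tilde F=T^{-p}\tilde h^q$, and let $P\subset A$ be the image of $\Fix\tilde F$.
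Then $P\subset\Int A$.
Moreover, $P$ is the zero set of the continuous integer-valued function $\delta_{\tilde F}$ on $\Fix\hat h^q$, so it is compact and open in $\Fix\hat h^q$.
For $g\in G$ we have $\tilde g\tilde h\tilde g^{-1}=T^k\tilde h$, and $k=0$ since conjugation preserves boundary translation numbers.
Hence $P$ is $G$-invariant.

We claim that $P\neq\varnothing$.
Otherwise, for $n>\max|\delta_{\tilde F}|$, the map induced by $\tilde F$ on $\tilde A/\langle T^n\rangle$ has no fixed points, and 1) of Theorem~\ref{th:tools} applies.

Suppose an essential curve is disjoint from its image.
We may take it smooth and interior.
Then the two curves bound an annulus of area $nq\,|\Flux(h)|=0$, which is impossible.

Suppose an arc is disjoint from its image, and let $\alpha$ be a lift of this arc to $\tilde A$.
If $\tilde F(\alpha)$ lies to the right of $\alpha$, then $\tilde F$ maps the part of $\tilde A$ to the right of each $T^{nj}(\alpha)$ into itself.
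So the Birkhoff sums of $\delta_{\tilde F}$ are bounded below, and $I(\tilde F)\subset[0,\infty)$.
If $\tilde F(\alpha)$ lies to the left, then $I(\tilde F)\subset(-\infty,0]$.
However, $I(\tilde F)\supset qI(\tilde h)-p$ contains numbers of both signs.
This proves the claim.

By Proposition~\ref{pr:measure}, applied in $\Int A$, the set $P$ carries a $G$-invariant probability measure $\mu$, and $\tau_\mu(\tilde h)=p/q$.
It remains to take two different values of $p/q$.
\end{proof}

\begin{corollary}\label{cor:no_twist}
If a finitely generated group $G\subset\DM$ preserves $(W,c)$, then no virtually null central element $f\in G$ twists $(W,c)$.
\end{corollary}
\begin{proof}
Every homomorphism $G\to\RR$ vanishes on $f$, so $\Flux(f)=0$.
If $f$ twisted $(W,c)$, Lemma~\ref{lm:two_measures} would give a homomorphism $g\mapsto\tau_{\mu_1}(\tilde g)-\tau_{\mu_2}(\tilde g)$ which is non-zero on $f$.
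\end{proof}

Call $h\in\DM$ \emph{braided} if there is a finite, possibly empty, $h$-invariant set $E$ such that $M\setminus E$ has negative Euler characteristic and $h$ has infinite order in the mapping class group $\Mod(M,E)$.

\begin{lemma}\label{lm:periods}
If $h$ has periodic points of arbitrarily large periods, then it is braided.
\end{lemma}
\begin{proof}
Take a finite invariant set $E_0$ such that $M\setminus E_0$ has negative Euler characteristic.
We may assume that some $h^k$, $k\geq1$, is trivial in $\Mod(M,E_0)$.
Let $O$ be an orbit of period greater than $k$ disjoint from $E_0$.
By the Birman exact sequence, the class of $h^k$ in $\Mod(M,E_0\cup O)$ belongs to the braid group of $M\setminus E_0$, which is torsion free.
This class permutes $O$ non-trivially, so it has infinite order.
\end{proof}

\begin{lemma}\label{lm:braided}
Let $h$ be a braided central element of a group $G\subset\DM$.
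Then one of the following holds:
\begin{itemize}
\item[\rm(a)] $h$ has a hyperbolic periodic point with finite $G$-orbit;
\item[\rm(b)] there is a marked domain $(W,c)$ with $W\cap\Fix h=\varnothing$ which is preserved by a finite index subgroup $G_0\subset G$ and twisted by a power of $h$ lying in $G_0$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose $h$ has positive entropy.
By 2) of Theorem~\ref{th:tools} some $h^n$ has a hyperbolic fixed point $p$.
The fixed points of $h^n$ at which $Dh^n$ has the same trace as at $p$ form a compact discrete $G$-invariant set.
This gives (a).

Suppose now that the entropy is zero.
Replacing $h$ by a power, assume that $E\subset K:=\Fix h$.
By 3) of Theorem~\ref{th:tools} a power $F$ of $h$ is isotopic relative to $K$ to a product $\varphi$ of powers of smooth Dehn twists supported in disjoint annuli of $M\setminus K$.
Merge the annuli that are parallel in $M\setminus K$.
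Then discard those with zero exponent and those whose core bounds a disk containing at most one point of $K$.
As $h$ is braided, at least one core curve $c$ remains.

Let $W$ be the component of $M\setminus K$ containing $c$, and let $\mathcal{R}$ be the finite set of remaining core curves lying in $W$.
Since $W\subset M\setminus E$, it is covered by $\HH$.
A cusp of $W$ is a punctured disk around an isolated point of $K$, so the curves of $\mathcal{R}$ are represented by hyperbolic transformations.
The group $G$ permutes the components of $M\setminus K$ and preserves their areas.
Hence the stabilizer $G_W$ of $W$ has finite index.

\smallskip
{\bf Step 1.}
{\em The lifts of $F|_W$ and $\varphi|_W$ related by the isotopy agree on $\partial\HH$.}

Let $\psi_t$ be an isotopy relative to $K$ from $\id$ to $\psi=\varphi^{-1}F$, and let $\tilde\psi$ be the end of its lift to $\HH$ starting at the identity.
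This map is quasiconformal and commutes with the deck group.
So it extends to $\overline{\HH}$ and fixes the limit set $\Lambda$ pointwise.

Suppose $\tilde\psi(\zeta)\neq\zeta$ for some $\zeta\in\partial\HH\setminus\Lambda$.
Let $B$ be the intersection of $\HH$ with a round disk about $\zeta$, so small that $\pi|_B$ is injective and $\tilde\psi(\zeta)\notin\overline{B}$.
Take $w_n\in B$ tending to $\zeta$.
As $\zeta\notin\Lambda$, the points $\pi(w_n)$ leave every compact subset of $W$, and we may assume that they converge to some $p\in K$.
Then the paths $t\mapsto\psi_t(\pi(w_n))$ converge uniformly to $p$.
Their lifts join $w_n$ to $\tilde\psi(w_n)$, and so contain arcs $\gamma_n\subset B$ with Euclidean diameters bounded away from zero.

Fix a closed disk $C\subset B$.
The conformal moduli of the families of paths in $B$ joining $C$ to $\gamma_n$ are bounded away from zero.
But $\pi$ maps them conformally into the families of paths in $M$ joining $\pi(C)$ to $\pi(\gamma_n)$.
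The moduli of the latter tend to zero, because $\pi(\gamma_n)$ shrinks to $p\notin\pi(C)$.
This is a contradiction.

\smallskip
{\bf Step 2.}
{\em Let $(W,c')$ be a marked domain preserved by $F$.
Then the two boundary translation numbers of $F$ in its annulus $A$ differ if and only if $c'$ is homotopic in $W$, up to orientation, to a curve of $\mathcal{R}$.}

By Step 1 we may replace $F$ by $\varphi$.
A curve whose class is fixed by a multitwist has zero geometric intersection with the twisting curves, see \cite[Ch.~4]{Iv}.
We apply this in a compact essential subsurface of $W$ containing all the annuli and homotopies involved.
So either $c'$ is homotopic to a curve of $\mathcal{R}$, or it can be added to $\mathcal{R}$ with exponent zero.
In both cases let $n$ be its exponent.

The annulus around $c'$ lifts homeomorphically to an annulus $\hat N\subset\Int A$.
Remove from $\Int A$ the preimages of the interiors of all the annuli, and let $\Omega_0,\Omega_1$ be the two components adjacent to $\hat N$.
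They are fixed pointwise by $\hat\varphi$.
If $\Omega_i$ were compact, it would be an annulus, since its boundary circles are essential.
Then either two of our curves would be parallel or $W$ would be a torus, and both cases are excluded.
So each $\Omega_i$ accumulates on the boundary circle of $A$ lying on its side.
The lift of $\hat\varphi$ which is fixed over $\Omega_i$ therefore has translation number zero on the corresponding boundary line.
These two lifts differ by $T^{\pm n}$, so the boundary translation numbers of any lift differ by $|n|$.

\smallskip
Since $G_W$ commutes with $F$, Step 2 shows that it permutes the homotopy classes of the curves of $\mathcal{R}$.
Hence the subgroup $G_0$ preserving $(W,c)$ has finite index.
It contains $F$, and $F$ twists $(W,c)$.
\end{proof}

\section{Central elements}\label{sect:central}

Recall that if $f\in\DM$ is isotopic to the identity, then an isotopy determines a \emph{rotation vector} $\rho(x)\in H_1(M;\RR)$ for almost every $x$.
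The average of $\rho$ over $M$ is the \emph{mean rotation vector}.
It vanishes for some isotopy if and only if $f$ is Hamiltonian, see \cite[\S2]{FH03}.

For $M=T^2=\RR^2/\ZZ^2$ we may assume by Moser's theorem that $\omega$ is a constant form.
A lift of $g\in\DM$ is then $x\mapsto L_gx+u(x)$, with $L_g\in\SL_2(\ZZ)$ and $u$ periodic.
Denoting by $\bar u$ the average of $u$, we get a homomorphism
\begin{equation}\label{eq:Phi}
\Phi:\mathcal{D}(T^2,\omega)\longrightarrow T^2\rtimes\SL_2(\ZZ),\qquad\Phi(g)=(\bar u \bmod\ZZ^2,\ L_g),
\end{equation}
whose kernel consists of the Hamiltonian diffeomorphisms.
If $L_g$ is the unit matrix, the averages of $u$ over all $g$-invariant probability measures form the \emph{rotation set} of the lift.
It is compact and convex.

\begin{theorem}\label{th:periodic}
{\rm 1)} {\rm\cite[Theorem~1.1]{FH03}.}
A non-trivial Hamiltonian diffeomorphism of $M$, having at least three fixed points if $M=S^2$, has periodic points of arbitrarily large periods.

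{\rm 2)} {\rm\cite[\S4]{FH13}.}
An area preserving homeomorphism of a closed annulus which is isotopic to the identity and has mean rotation number $0\in\RR/\ZZ$ has an interior fixed point.

{\rm 3)} {\rm\cite{Fr89,Fr95}.}
Consider a lift of an area preserving homeomorphism of $T^2$ isotopic to the identity.
Every rational interior point of its rotation set is the rotation vector of a periodic point.
If the rotation set is a segment, the same is true for all its rational points.

{\rm 4)} {\rm\cite{CZ}.}
Every Hamiltonian isotopy $\{h_t\}_{t\in[0,1]}$ of $T^2$ has a contractible closed trajectory.
\end{theorem}

For surfaces of higher genus we need a lemma on geodesic currents, close to the decomposition results of \cite{EM}.
Let $M=\HH/\Pi$ be hyperbolic.
A \emph{geodesic current} is a locally finite $\Pi$-invariant measure on the space of geodesics of $\HH$.
The geometric intersection number extends to a continuous, bilinear, $\Mod(M)$-invariant pairing $i(\cdot,\cdot)$ on currents \cite{Bo}.

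\begin{lemma}\label{lm:current}
Let $\nu$ be a geodesic current invariant under a subgroup $\Gamma\subset\Mod(M)$.
Then there are a finite, possibly empty, union $\sigma$ of disjoint simple closed geodesics and a finite index subgroup $\Gamma_0\subset\Gamma$ with the following properties.
The group $\Gamma_0$ preserves each oriented curve of $\sigma$ and each component of $M\setminus\sigma$.
Every geodesic of $\supp\nu$ projects either onto a curve of $\sigma$, or into a component of $M\setminus\sigma$ on which all elements of $\Gamma_0$ are homotopic to the identity.
\end{lemma}
\begin{proof}
If $i(\nu,\lambda)=0$, then no geodesic of $\supp\nu$ crosses a geodesic of $\supp\lambda$.
Let $Y'$ be the interior of a subsurface with geodesic boundary which is filled by a family of simple closed geodesics, or by the two invariant laminations of a pseudo-Anosov map of $Y'$.
Then every complete geodesic meeting $Y'$ crosses a member of this family.
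Hence
\begin{itemize}
\item[$(*)$] if all members of such a family have zero intersection with $\nu$, then no geodesic of $\supp\nu$ meets $Y'$.
\end{itemize}

Let $\mathcal{Z}$ be the $\Gamma$-invariant set of simple closed geodesics $a$ with $i(\nu,a)=0$.
Split it into classes, two curves being in one class if they are joined by a chain of curves of $\mathcal{Z}$ in which consecutive ones cross.
There are finitely many classes, and each of them either is a single curve or fills a subsurface.
Let $\sigma$ consist of these single curves and of the geodesic boundaries of these subsurfaces.
It is $\Gamma$-invariant.
By $(*)$ each geodesic of $\supp\nu$ projects onto a curve of $\sigma$ or into a component $Y$ of $M\setminus\sigma$ containing no curve of $\mathcal{Z}$.

Let $\Gamma_0$ consist of the elements which preserve all oriented curves of $\sigma$ and act trivially on $H_1(M;\ZZ_3)$.
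They are pure in the sense of \cite[Ch.~1]{Iv}.
Suppose $\gamma\in\Gamma_0$ is non-trivial on a component $Y$ as above.
Then either $\gamma$ is pseudo-Anosov on a subsurface $Y'\subset Y$, or $\gamma|_Y$ is a multitwist with a twisting curve $a\subset Y$.

Note that $i(\nu,\gamma^nb)=i(\nu,b)$ for every closed curve $b$.
So if $\varepsilon_n\to0$ and $\varepsilon_n\gamma^{\pm n}b$ converges to a current $\lambda$, then $i(\nu,\lambda)=0$.
In the first case, taking $b\subset Y'$, we obtain in this way both invariant laminations of $\gamma|_{Y'}$.
By $(*)$ all simple closed geodesics in $Y'$ then belong to $\mathcal{Z}$.
In the second case take $b\subset Y$ crossing $a$, and $\varepsilon_n=1/n$.
The limit is a weighted multicurve containing $a$, so $a\in\mathcal{Z}$.
Both conclusions contradict the choice of $Y$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:central}}
Let $f\in G$ be a virtually null central element of infinite order.
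These assumptions persist when $G$ is replaced by a finite index subgroup and $f$ by a non-zero power lying in it, and we will make such replacements freely.

\smallskip
{\bf Step 1.}
{\em No non-zero power of $f$ is braided. In particular, the periods of the periodic points of $f$ are bounded.}

Suppose $f$ is braided.
Case (b) of Lemma~\ref{lm:braided} is excluded by Corollary~\ref{cor:no_twist}.
In case (a) we may assume that $G$ fixes a hyperbolic fixed point $p$ of $f$.
Then $D_pg$ preserves the unstable line of $D_pf$ for all $g\in G$.
The logarithm of the modulus of its eigenvalue on this line is a homomorphism $G\to\RR$ which is non-zero on $f$, a contradiction.
(This is Katok's expansion homomorphism, see \cite[\S3]{FH13}.)
The second assertion follows from Lemma~\ref{lm:periods}.

\smallskip
{\bf Step 2.}
{\em $M$ is not a sphere.}

On $S^2$ the map $f$ is Hamiltonian.
It has a fixed point by the Lefschetz theorem, and a second one by Poincar\'e recurrence and the Brouwer plane translation theorem.
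By Step 1 and 1) of Theorem~\ref{th:periodic} it has no other periodic points.
So we may assume that $G$ fixes both of these points.
Blowing them up, we get an area preserving action of $G$ on a closed annulus by homeomorphisms isotopic to the identity.
The mean rotation number is a homomorphism $G\to\RR/\ZZ$, so it vanishes on a power of $f$.
By 2) of Theorem~\ref{th:periodic}, $f$ has a third periodic point, a contradiction.

\smallskip
{\bf Step 3.}
{\em The genus of $M$ is less than $2$.}

Suppose $M=\HH/\Pi$.
By Step 1, with $E=\varnothing$, we may assume that $f$ is isotopic to the identity.
By Step 1 and 1) of Theorem~\ref{th:periodic} it is not Hamiltonian, so $\int_M\rho\,\omega\neq0$.

Let $\tilde f$ be the unique lift of $f$ commuting with $\Pi$.
It moves points by a distance at most some constant $C$.
By uniqueness it commutes with the group $\tilde G$ of all lifts of elements of $G$.
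The latter group acts on $\overline{\HH}$, and so on the space of geodesics.

Let $\tilde X$ be the set of $x\in\HH$ for which $\tilde f^n(x)$ converges, as $n\to-\infty$ and as $n\to+\infty$, to two distinct points of $\partial\HH$.
Let $\ell(x)$ be the geodesic running from the first limit to the second one, cf.~the tracking geodesics of \cite{GGL}.
The set $\tilde X$ is Borel and $\tilde G$-invariant, and $\ell$ is $\tilde G$-equivariant.
Denote by $X$ the image of $\tilde X$ in $M$.

A bounded Borel fundamental domain of $\Pi$ turns $\tilde f$ into a bounded cocycle over $f$ with values in $\Pi\subset\mathrm{PSL}_2(\RR)$.
Apply the Oseledets theorem to it.
Almost every point with positive exponent lies in $X$, the two limits being the two Oseledets directions.
At a point with zero exponent the lifted orbit has sublinear displacement.
Hence $\rho=0$ almost everywhere outside $X$, and
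\begin{equation}\label{eq:rotX}
\int_X\rho\,\omega\neq0.
\end{equation}

We now construct a $G$-invariant current.
Fix $o\in\HH$.
For $x\in\tilde X$ let $q(x)$ be the orthogonal projection of $x$ to $\ell(x)$, and let $t(x)$ be the signed distance along $\ell(x)$ from the projection of $o$ to $q(x)$.
Along an $\tilde f$-orbit the function $t$ runs from $-\infty$ to $+\infty$ with steps of size at most $C$.
Let $\Omega$ consist of the first point with $t\geq0$ on each orbit.
Then $0\leq t\leq C$ on $\Omega$.
Define $\nu$ as the image under $\ell$ of the lifted area on $\Omega$.

Both $\ell$ and the area are $\tilde f$-invariant, so any other Borel fundamental domain for $\tilde f$ in $\tilde X$ gives the same measure.
Hence $\nu$ is $\tilde G$-invariant.
If $x\in\Omega$ and $\ell(x)$ meets the ball of radius $r$ about $o$, then $q(x)$ lies in the ball of radius $r+C$.
The latter is covered by finitely many fundamental domains of $\Pi$.
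Since $q$ is $\Pi$-equivariant, the $q$-preimage of each of them has area at most that of $M$.
So $\nu$ is locally finite, and after forgetting orientations it is a $G$-invariant geodesic current.
Moreover, $\ell(x)\in\supp\nu$ for almost all $x\in\tilde X$.

Apply Lemma~\ref{lm:current} to the image of $G$ in $\Mod(M)$, and replace $G$ by the preimage of $\Gamma_0$.
Let $Y$ range over the curves of $\sigma$ and those components of $M\setminus\sigma$ on which $G$ is homotopically trivial.
Let $X_Y\subset X$ consist of the points whose geodesic projects into $Y$.
Up to a null set, $X$ is the disjoint union of the sets $X_Y$.
By Eq.~\eqref{eq:rotX} there are $Y$ and a closed $1$-form $\eta$ on $M$ such that
\begin{equation}\label{eq:rotY}
\int_{X_Y}\langle\eta,\rho\rangle\,\omega\neq0.
\end{equation}

Let $\tilde Y\subset\HH$ be a component of the preimage of $Y$, let $\Delta\subset\Pi$ be its stabilizer, and let $\Lambda$ be the limit set of $\Delta$.
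Then $N=(\overline{\HH}\setminus\Lambda)/\Delta$ is a compact surface.
Every $g\in G$ has a lift $\tilde g$ commuting with $\Delta$, unique up to the center of $\Delta$.
These lifts fix $\Lambda$ pointwise and define an action of $G$ on $N$.
The $G$-invariant subset $\{x\in\tilde X\mid\ell(x)\subset\tilde Y\}/\Delta$ of $N$ projects bijectively onto $X_Y$.
So the area on it is a finite $G$-invariant measure $\mu$ on $N$.

Let $U$ be a primitive of the lift of $\eta$ to $\HH$.
Choose a continuous function $U'$ on $\overline{\HH}\setminus\Lambda$ with the same increments as $U$ under the elements of $\Delta$.
Then $U'\circ\tilde g-U'$ descends to a continuous function on $N$, and
\[
R(\tilde g)=\int_N(U'\circ\tilde g-U')\,d\mu
\]
is additive in $\tilde g$.
The difference $U-U'$ descends to a function $u$ on $\Int N$, and $u\circ f-u$ is bounded.
By the Birkhoff and Poincar\'e theorems the integral of $u\circ f-u$ with respect to $\mu$ is zero.
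Therefore $R(\tilde f)$ equals the integral in Eq.~\eqref{eq:rotY}, and $R(\tilde f)\neq0$.

If $Y$ is a subsurface, then $\Delta$ has trivial center.
So $R$ is a homomorphism $G\to\RR$ which is non-zero on $f$, a contradiction.
If $Y$ is a curve, then $G$ preserves the marked domain $(M,Y)$, whose annulus is $N$.
We can take for $U'$ a multiple of the coordinate $x$, so $I(\tilde f)$ contains a non-zero number.
It also contains $0$, since $\tilde f$ is fixed on $\partial\HH$.
This contradicts Corollary~\ref{cor:no_twist}.

\smallskip
{\bf Step 4.}
{\em If $M=T^2$, then no Hamiltonian diffeomorphism $h\neq\id$ commutes with $G$.}

Suppose such an $h$ exists.
The element $f$ remains central and virtually null in the group generated by $G$ and $h$, so we may assume that $h$ is a central element of $G$.
Elements of infinite order in $\SL_2(\ZZ)$ have abelian centralizers.
Hence $L_f$ has finite order, and we may assume that $f$ is isotopic to the identity.

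We claim that, after passing to a finite index subgroup, {\em there is a $G$-invariant probability measure $\mu$ on $T^2$ for which $f$ has a rational rotation vector.}
By 1) of Theorem~\ref{th:periodic} and Lemma~\ref{lm:periods}, $h$ is braided, so Lemma~\ref{lm:braided} applies to it.
In case (a) take the uniform measure on the finite orbit.

In case (b) we may assume that $G$ preserves $(W,c)$ and that $h^k\in G$ twists it.
By 4) of Theorem~\ref{th:periodic}, a Hamiltonian isotopy from $\id$ to $h$ has a contractible closed trajectory through some $p\in\Fix h$, and $p\notin W$.
Composing it with a contractible loop of translations and iterating, we get an isotopy from $\id$ to $h^k$ which fixes $p$ and has zero flux.
Under this isotopy $c$ sweeps out a cylinder of zero signed area in $T^2\setminus\{p\}$.
A homotopy from $c$ to $h^k(c)$ in $W$ is a cylinder of signed area $\pm\Flux(h^k)$.
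The two cylinders form a $2$-cycle in $T^2\setminus\{p\}$, where $\omega$ is exact.
Hence $\Flux(h^k)=0$.

Lemma~\ref{lm:two_measures} now gives a $G$-invariant probability measure $\mu_1$ with compact support in $\Int A$.
As $\tau_{\mu_1}$ modulo $\ZZ$ is a homomorphism on $G$, the number $\tau_{\mu_1}(\tilde f)$ is rational.
Lift $\pi$ to a map $\hat\pi:\HH\to\RR^2$.
It intertwines $\tilde f$ with a lift of $f$ to $\RR^2$, and $T$ with the translation by the class $[c]\in\ZZ^2$.
The map $\hat\pi(x,y)-x[c]$ is $T$-invariant, so it is bounded over $\supp\mu_1$.
Thus the image $\mu$ of $\mu_1$ in $T^2$ has the rational rotation vector $\tau_{\mu_1}(\tilde f)[c]$, and the claim is proved.

Passing to a power of $f$, choose a lift $f_1$ of $f$ to $\RR^2$ for which the rotation vector of $\mu$ is $0$.
Let $v$ be the mean rotation vector of $f_1$.
If $v$ were rational, a power of $f$ would be Hamiltonian, contrary to Step 1 and 1) of Theorem~\ref{th:periodic}.
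So $\Phi(f)$ has infinite order.
Hence $\Phi(G)$ is not abelian, and $L_g$ differs from the unit matrix for some $g\in G$.

The conjugate of $f_1$ by a lift of $g$ is a lift of $f$ for which $\mu$ again has rotation vector $0$.
It therefore equals $f_1$, whence $L_gv=v$.
So $v$ is a non-zero real multiple of an integer vector, and the segment $[0,v]$ in the rotation set of $f_1$ contains infinitely many rational points.
The rotation set either is a segment or has interior points.
In both cases 3) of Theorem~\ref{th:periodic} gives periodic points with infinitely many distinct rotation vectors.
As these vectors lie in a bounded set, the periods are unbounded.
This contradicts Step 1 and proves Theorem~\ref{th:central}. \qed

\section{Proof of Theorem~\ref{th:main}}\label{sect:main}

The facts on mapping class groups used in this section can be found in \cite[Chapters 3, 4 and 9]{FM}.

\smallskip
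$(1)\Rightarrow(2)$.
The group $\Mod(\Sigma_0)$ is trivial, and $\Mod(\Sigma_1)=\SL_2(\ZZ)$ has a free subgroup of rank $2$ and finite index, which embeds into $P_3$.
By the Birman--Hilden theorem, the quotient of $\Mod(\Sigma_2)$ by the hyperelliptic involution is the mapping class group of the sphere with six marked points.
The pure subgroup of the latter has finite index and is a direct factor of $P_5$.
The involution acts non-trivially on $H_1(\Sigma_2;\ZZ_3)$, so it is avoided by a finite index subgroup.
Hence some finite index subgroup of $\Mod(\Sigma_2)$ embeds into $P_5$.
It remains to apply Theorem~\ref{th:rfrs}.

\smallskip
$(2)\Rightarrow(3)$.
Let $H$ be a finite index normal subgroup of $\Mod(\Sigma_g)$ embedded into $\Hd$, and let $Q$ be the quotient.
By \cite{KrK}, $\Mod(\Sigma_g)$ embeds into $H^Q\rtimes Q\subset\Hd^Q\rtimes Q$.
Realize $Q$ as the deck group of a connected regular covering $M$ of a closed oriented surface, and lift an area form to $M$.
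The preimage of a small Darboux disk consists of disjoint disks which are permuted freely by $Q$.
Letting one copy of $\Hd$ act on each of them, we obtain an embedding $\Hd^Q\rtimes Q\subset\DM$.

\smallskip
$(3)\Rightarrow(4)$ is evident.

\smallskip
$(4)\Rightarrow(1)$.
Suppose $g\geq3$ and a finite index subgroup $\Gamma\subset\Mod(\Sigma_g)$ is embedded into $\DM$.
Cut $\Sigma_g$ along a curve $a$ into a surface $\Sigma'$ of genus $g-1$ and a surface $\Sigma''$ of genus $1$.
Their mapping class groups relative to the boundary are commuting subgroups of $\Mod(\Sigma_g)$.

The kernel $U$ of the capping homomorphism $\Mod(\Sigma')\to\Mod(\Sigma_{g-1})$ is the fundamental group of the unit tangent bundle of $\Sigma_{g-1}$, and the Dehn twist $t_a$ is the class of the fiber.
Since $g-1\geq2$, each finite index subgroup of $U$ is the fundamental group of a circle bundle over a closed oriented surface with non-zero Euler number.
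In the first homology of such a bundle the fiber has finite order.
(This property of Dehn twists was exploited in \cite{Br,Pu}.)
Thus a non-zero power $f\in\Gamma$ of $t_a$ is a virtually null central element of infinite order in the finitely generated group $G=U\cap\Gamma$.

By Theorem~\ref{th:central}, $M$ is a torus and the homomorphism $\Phi$ from Eq.~\eqref{eq:Phi} is injective on the centralizer of $G$.
In particular, $\Phi(f)$ has infinite order.

The centralizer of $\Phi(f)$ in $T^2\rtimes\SL_2(\ZZ)$ is solvable, because its image in $\SL_2(\ZZ)$ is abelian.
This is clear if $L_f$ has infinite order.
Otherwise a power of $\Phi(f)$ is the translation by some $w\in T^2$ of infinite order.
A matrix fixing $w$ has eigenvalue $1$, and a subgroup of $\SL_2(\ZZ)$ consisting of unipotent matrices is abelian.

The group $\Gamma\cap\Mod(\Sigma'')$ commutes with $G$, so $\Phi$ embeds it into that solvable centralizer.
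But $\Mod(\Sigma'')$ is the braid group on three strands, and its finite index subgroups contain non-abelian free groups.
This contradiction proves Theorem~\ref{th:main}. \qed

\begin{thebibliography}{99}

\bibitem{Ag} I.~Agol, \emph{Criteria for virtual fibering}, J. Topol. \textbf{1} (2008), 269--284.

\bibitem{AK} D.~V.~Anosov and A.~B.~Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trudy Moskov. Mat. Obshch. \textbf{23} (1970), 3--36.

\bibitem{BKK} H.~Baik, S.-h.~Kim, and T.~Koberda, \emph{Unsmoothable group actions on compact one-manifolds}, J. Eur. Math. Soc. \textbf{21} (2019), 2333--2353.

\bibitem{BCLP} F.~B\'eguin, S.~Crovisier, F.~Le~Roux, and A.~Patou, \emph{Pseudo-rotations of the closed annulus: variation on a theorem of J.~Kwapisz}, Nonlinearity \textbf{17} (2004), 1427--1453.

\bibitem{Bo} F.~Bonahon, \emph{The geometry of Teichm\"uller space via geodesic currents}, Invent. Math. \textbf{92} (1988), 139--162.

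\bibitem{Br} M.~R.~Bridson, \emph{Semisimple actions of mapping class groups on CAT(0) spaces}, Geometry of Riemann surfaces, London Math. Soc. Lecture Note Ser., vol.~368, 2010, 1--14.

\bibitem{CH} A.~Clark and S.~Hurder, \emph{Embedding solenoids in foliations}, Topology Appl. \textbf{158} (2011), 1249--1270.

\bibitem{CZ} C.~Conley and E.~Zehnder, \emph{The Birkhoff--Lewis fixed point theorem and a conjecture of V.~I.~Arnold}, Invent. Math. \textbf{73} (1983), 33--49.

\bibitem{EM} V.~Erlandsson and G.~Mondello, \emph{Ergodic invariant measures on the space of geodesic currents}, Ann. Inst. Fourier \textbf{72} (2022).

\bibitem{FF} B.~Farb and J.~Franks, \emph{Groups of homeomorphisms of one-manifolds III: nilpotent subgroups}, Ergodic Theory Dynam. Systems \textbf{23} (2003), 1467--1484.

\bibitem{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.

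\bibitem{Fr89} J.~Franks, \emph{Realizing rotation vectors for torus homeomorphisms}, Trans. Amer. Math. Soc. \textbf{311} (1989), 107--115.

\bibitem{Fr95} J.~Franks, \emph{The rotation set and periodic points for torus homeomorphisms}, Dynamical systems and chaos, World Scientific, 1995, 41--48.

\bibitem{FH03} J.~Franks and M.~Handel, \emph{Periodic points of Hamiltonian surface diffeomorphisms}, Geom. Topol. \textbf{7} (2003), 713--756.

\bibitem{FH12} J.~Franks and M.~Handel, \emph{Entropy zero area preserving diffeomorphisms of $S^2$}, Geom. Topol. \textbf{16} (2012), 2187--2284, arXiv:1002.0318.

\bibitem{FH13} J.~Franks and M.~Handel, \emph{Some virtually abelian subgroups of the group of analytic symplectic diffeomorphisms of $S^2$}, arXiv:1204.3961; J. Mod. Dyn. \textbf{7} (2013).

\bibitem{GGL} A.~Garc\'ia-Sassi, P.-A.~Guih\'eneuf, and P.~Lessa, \emph{Geodesic tracking and the shape of ergodic rotation sets}, preprint, 2023.

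\bibitem{Gu} L.~Guillou, \emph{Th\'eor\`eme de translation plane de Brouwer et g\'en\'eralisations du th\'eor\`eme de Poincar\'e--Birkhoff}, Topology \textbf{33} (1994), 331--351.

\bibitem{Iv} N.~V.~Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr., vol.~115, Amer. Math. Soc., 1992.

\bibitem{Kap} M.~Kapovich, \emph{RAAGs in Ham}, Geom. Funct. Anal. \textbf{22} (2012), 733--755.

\bibitem{Kat} A.~Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES \textbf{51} (1980), 137--173.

\bibitem{KK} S.-h.~Kim and T.~Koberda, \emph{Anti-trees and right-angled Artin subgroups of braid groups}, Geom. Topol. \textbf{19} (2015), 3289--3306.

\bibitem{KrK} M.~Krasner and L.~Kaloujnine, \emph{Produit complet des groupes de permutations et probl\`eme d'extension de groupes. III}, Acta Sci. Math. Szeged \textbf{14} (1951), 69--82.

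\bibitem{Ma} S.~Maksymenko, \emph{Structure of the fundamental groups of orbits of smooth functions on surfaces}, arXiv:1408.2612.

\bibitem{Pu} A.~Putman, \emph{A note on the abelianizations of finite-index subgroups of the mapping class group}, Proc. Amer. Math. Soc. \textbf{138} (2010), 753--758.

\bibitem{WY} X.~Wu and S.~Ye, \emph{Pure braid groups are RFRS but not virtually special}, arXiv:2608.13978.

\end{thebibliography}

\end{document}
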